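# POLYNOMIAL MIXING OF THE KAWASAKI DYNAMICS FOR THE LONG RANGE ISING CHAIN IN THE COEXISTENCE REGION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin exchange dynamics of the Ising ferromagnet on a ring of $L$ sites with couplings $J(n)=n^{-2+\alpha}$, $0<\alpha<1/2$. The temperature is small and fixed, and the conserved magnetization lies strictly between those of the two pure phases, so that at equilibrium the phases are separated. We prove that the mixing time from the worst initial configuration is at most a power of $L$, and that the relaxation time is at least of order $L^3$.

*AMS Mathematics Subject Classification:* Primary 60K35, secondary 82C20, 60J27.

*Key words:* Kawasaki dynamics, long range interaction, phase separation, spectral gap.

## 1 Introduction and main results

The subject of this paper is an Ising chain with ferromagnetic couplings $J(n)=n^{-2+\alpha}$ which evolves by exchanges of neighbouring spins. This dynamics, due to Kawasaki [21], conserves the magnetization.

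Dyson [12] proved that the chain orders at low temperature when $0<\alpha<1$, and Fröhlich & Spencer [15] treated $\alpha=0$. Contours and cluster expansions for $\alpha>0$ can be found in [7], [3]. If the magnetization is constrained to lie between those of the pure phases, the system splits into two regions. This was shown for the planar short range model by Minlos & Sinai [28] and Dobrushin, Kotecký & Shlosman [10]. Cassandro, Merola & Picco [8] proved it for the long range chain with plus boundary conditions and a large nearest neighbour coupling.

Much less is known about the time needed to reach such a state. Under strong mixing conditions the relaxation time of the Kawasaki dynamics in a box of side $L$ is of order $L^2$, see Lu & Yau [25] and [6]. For the short range model in dimension $d$, Cancrini, Cesi & Martinelli [5] bounded it by $\exp(CL^{d-1})$ at every temperature. They also showed that this order is attained in the planar coexistence region with free boundary conditions, where the droplet sticks to a corner. In 2001 Favrin, Marinari & Martinelli [13] argued that with plus or periodic boundary conditions the slowest mode should be the random walk of the droplet, so that the relaxation time should be polynomial.

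To our knowledge, polynomial relaxation in the presence of phase separation has not been proved at fixed temperature for any Ising model with summable translation invariant couplings. The motion of a droplet has been described when the temperature tends to zero [17], and there are rapid mixing results on other graphs, see [2], [22]. For the non conservative Glauber dynamics with plus boundary conditions in the plane, the bounds of [27], [26] were recently improved to a polynomial one by Ganguly & Gheissari [16]. These three works handle the worst initial state through monotonicity, which the Kawasaki dynamics does not have.

We solve the conservative problem for the long range chain. On the ring $\Lambda=\mathbb Z/L\mathbb Z$, with distance $|x-y|$, let
$$
H(\sigma)=-\sum_{\{x,y\}\subset\Lambda}J(x-y)\,\sigma_x\sigma_y,\qquad J(x-y)=|x-y|^{-2+\alpha}. \tag{1.1}
$$
Let $\mu^\pm$ be the plus and minus Gibbs states on $\mathbb Z$ at inverse temperature $\beta$, and let $m=\mu^+(\sigma_0)$. We show that if $0<\alpha<1/2$, $\beta$ is large, and the magnetization per site stays in a compact subset of $(-m,m)$, then the relaxation and mixing times lie between $cL^3$ and a power of $L$. The usual path arguments pay the exponential of the interaction across a cut, which here is $\exp(CL^\alpha)$.

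The proof shows that no set of configurations can trap the dynamics. There are three mechanisms of escape.

**1** On a window of length of order $(\log L)^{1/\alpha}$, equilibrium is reached at polynomial cost. Afterwards the middle of the window contains at most one interface.

**2** An excessive fluctuation inside one phase can be overwritten with a fresh sample of that phase. A small displacement of an interface absorbs the change of magnetization.

**3** If there are two droplets or more, the energy is a strictly concave function of the position of any one of them. That droplet can therefore move downhill.

The assumption $\alpha<1/2$ makes the interaction between an interface and the thermal fluctuations summable over scales. We do not treat $1/2\le\alpha<1$ or the planar model. We expect the true exponent to be $3$, but our upper bound does not give it.

Section 2 contains the theorem and its reduction to two propositions. Section 3 collects the tools. The propositions are proved in sections 4 and 5, and the appendix proves the equilibrium estimates.

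## 2 Definitions and main result

An *arc* is an interval of $\Lambda$. For a function $f$ on $\Lambda$ we write $S_I(f)=\sum_{x\in I}f(x)$. The configuration obtained from $\sigma$ by flipping the spins in $I$ is $\sigma^I$, and the one obtained by exchanging the spins at $x$ and $x+1$ is $\sigma^{x,x+1}$. We set $w(\sigma)=e^{-\beta H(\sigma)}$ and $w(A)=\sum_{\sigma\in A}w(\sigma)$.

Fix $\delta\in(0,m)$ and an integer $M\equiv L \pmod 2$ with
$$
|M|\le (m-\delta)L. \tag{2.1}
$$
Let $\Sigma=\{\sigma\in\{-1,1\}^\Lambda: S_\Lambda(\sigma)=M\}$, and let $\nu=w/w(\Sigma)$ on $\Sigma$. The Kawasaki dynamics jumps from $\sigma$ to $\sigma^{x,x+1}$ at rate $\min\{1,w(\sigma^{x,x+1})/w(\sigma)\}$. It is reversible for $\nu$, and its rates are bounded below because $J$ is summable. We denote by $t_{\rm rel}$ its inverse spectral gap and by $t_{\rm mix}$ its worst case total variation mixing time. For $A\subset\Sigma$ let
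$$
\partial(A)=\sum_{\sigma\in\Sigma}\sum_{x\in\Lambda}w(\sigma)\,\big|1_A(\sigma^{x,x+1})-1_A(\sigma)\big| .
$$

**Choice of the parameters.** Put
$$
\rho=(K\log L)^{1/\alpha},\qquad r_0=4\lceil N\rho\rceil .
$$
The *scales* are the numbers $r=2^jr_0$, $j\ge0$, up to the first one that exceeds $\delta L/8$, which we call $r_*$. Given $\alpha,\beta,\delta$, we first take $N$ large, then $K$ large, then $L$ large.

The constants $c,C$, and those implicit in $O(\cdot)$, depend only on $\alpha,\beta,\delta$, and **not** on $N$ or $K$. The letter $Q$ denotes exponents that may also depend on $N$ and $K$. All of these may change from line to line. For instance $e^{C\rho^\alpha}\le L^Q$.

**Definition 2.1.** *The segments of a function $\varepsilon:\Lambda\to\{-1,1\}$ are the maximal arcs on which it is constant. We call $\varepsilon$ a skeleton of $\sigma\in\Sigma$ at scale $r$ if all its segments have length at least $r$ and*
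$$
|S_I(\sigma-m\varepsilon)|\le\sqrt{\rho|I|}\qquad\text{for every arc with } |I|\le r. \tag{2.2}
$$
*Let $\mathcal G_r$ be the set of $\sigma\in\Sigma$ that have a skeleton at scale $r$. Let $\mathcal G$ be the set of those that have a skeleton at scale $r_*$ with exactly two segments.*

Splitting $\Lambda$ into arcs of length at most $r$, we get for $N$ large
$$
|M-mS_\Lambda(\varepsilon)|\le 2L\sqrt{\rho/r}\le \delta L/2. \tag{2.3}
$$
By (2.1), a skeleton therefore takes each of its two values on at least $\delta L/4$ sites.

**Definition 2.2.** *A set $D\subset\Sigma$ is $\gamma$-unstable if*
$$
w(A\cap D)\le\gamma\, w(A)+L^Q\,\partial(A)\qquad\text{for every }A\subset\Sigma .
$$

The values of $\gamma$ add up under unions of polynomially many sets.

**Theorem 2.3.** *For every $0<\alpha<1/2$ there is $\beta_0(\alpha)$ with the following property. For all $\beta\ge\beta_0$ and $\delta\in(0,m)$ there are $c>0$ and $Q<\infty$ such that, for $L$ large and every $M$ satisfying (2.1),*
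$$
cL^3\le t_{\rm rel}\le L^Q,\qquad t_{\rm mix}\le L^Q .
$$

The theorem rests on the next two statements, which hold under the same hypotheses.

**Proposition 2.4.** *The set $\Sigma\setminus\mathcal G_{r_0}$ is $L^{-2}$-unstable.*

**Proposition 2.5.** *(i) The set $\mathcal G_{r_0}\setminus\mathcal G$ is $L^{-2}$-unstable.*

*(ii) For every $A\subset\Sigma$ we have $w(A\cap\mathcal G)\,w(\mathcal G\setminus A)\le L^Q\,w(\Sigma)\,\partial(A)$.*

**Proof of Theorem 2.3.** The propositions give $w(A\setminus\mathcal G)\le 2L^{-2}w(A)+L^Q\partial(A)$. Taking $A=\Sigma$ yields $\nu(\mathcal G)\ge1-2L^{-2}$.

If $\nu(A)\le1/2$, then $\nu(\mathcal G\setminus A)\ge1/4$, so $w(A\cap \mathcal G)\le 4L^Q\partial(A)$ by (ii). Hence $w(A)\le L^Q\partial(A)$. The total jump rate is at most $L$, so Cheeger's inequality [20], [24] gives $t_{\rm rel}\le L^Q$. The bound on $t_{\rm mix}$ follows from $t_{\rm mix}\le t_{\rm rel}\log(4/\min\nu)$, see [24], and $\min\nu\ge e^{-CL}$.

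For the lower bound let $f(\sigma)=\sum_x\sigma_xe^{2\pi ix/L}$. By rotation invariance $\nu(f)=0$. For $\sigma\in\mathcal G$, summation by parts and (2.2) give $|f(\sigma)-mf(\varepsilon)|\le C\sqrt{\rho L}$. Both segments have length at least $\delta L/4$, so $|f(\varepsilon)|\ge cL$. The variance of $f$ is thus at least $cL^2$. An exchange changes $f$ by $O(1/L)$, so the Dirichlet form of $f$ is $O(1/L)$. ∎

## 3 Preparatory lemmata

The low temperature assumption enters only through the following lemma, proved in section 6.

**Lemma 3.1.** *For $\beta\ge\beta_0(\alpha)$ we have $m\ge1/2$, and the following hold.*

*(a) There is $\chi<\infty$ such that $\sum_y\tilde\mu(\sigma_x;\sigma_y)\le\chi$ for all $x$, whenever $\tilde\mu$ is the plus state on $\mathbb Z$ of couplings with $J(x-y)/2\le\tilde J_{xy}\le J(x-y)$.*

*(b) For every interval $I\subset\mathbb Z$ and every $\lambda>0$,*
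$$
\mu^+\big(|S_I(\sigma-m)|\ge\lambda\big)\le C|I|\exp\big(-c\min\{\lambda^\alpha,\lambda^2/|I|\}\big).
$$

**Energy estimates.** Fix a scale $r$. A function $f$ is *$a$-flat* if $|f|\le a$ and $|S_I(f)|\le a\sqrt{\rho|I|}$ for every arc $I$ of its domain with $|I|\le r$. It is *flat* if it is $a$-flat for some $a$ depending only on $\alpha,\beta,\delta$. In this section $a$ always denotes such a constant.

**Lemma 3.2.** *Let $I$ be an arc with $|I|\le ar$, and let $|g|\le a$. If $f$ is $a$-flat on $I$, then*
$$
\Big|\sum_{x\in I,\,y\notin I}J(x-y)f(x)g(y)\Big|\le C\rho^\alpha, \tag{3.1}
$$
*and the same holds on $\mathbb Z$. If $f$ is $a$-flat on $\Lambda$, then (3.1) also holds with $g(x)f(y)$ in place of $f(x)g(y)$.*

**Proof.** Let $I'$ be an arc at distance $d\ge1$ from a site $z$. Split it into at most two arcs along which the distance to $z$ increases. Summation by parts gives
$$
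\Big|\sum_{x\in I'}J(x-z)f(x)\Big|\le C\sum_{k\ge1}(d+k)^{\alpha-3}F(k),
$$
where $F(k)$ is the maximum of $|S_{I''}(f)|$ over the subarcs $I''$ of $I'$ of length at most $k$.

For $I'=I$ we have $F(k)\le C\min\{k,\sqrt{\rho k}\}$. Summing over $z\notin I$, and using $\alpha<1/2$, we obtain the bound
$$
C\sum_k k^{\alpha-2}\min\{k,\sqrt{\rho k}\}\le C\rho^\alpha .
$$
For $I'=\Lambda\setminus I$, the bound on $F(k)$ has the extra term $Ck\sqrt{\rho/r}$. Summed over $z\in I$, this term contributes at most $C\sqrt{\rho/r}\sum_{d\le ar}d^{\alpha-1}\le C\rho^\alpha(\rho/r)^{1/2-\alpha}$. ∎

We say that $\varepsilon:\Lambda\to\{-1,1\}$ has a *clean interface* at $b$ if it is constant on $[b-r/2,b)$ and on $[b,b+r/2)$, with opposite values.

**Lemma 3.3.** *Let $X$ be a spin configuration such that $X-m\varepsilon$ is $a$-flat, and let $I$ be an arc with $|I|\le r$. Then*
$$
H(X^I)-H(X)=m^2\big[H(\varepsilon^I)-H(\varepsilon)\big]+O(\rho^\alpha). \tag{3.2}
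$$
*If moreover $I$ lies on one side of a clean interface, within distance $a\rho$ of it, and $|I|\le a\sqrt{\rho r}$, then $H(X^I)-H(X)=O(\rho^\alpha)$.*

**Proof.** The left side of (3.2) equals $2\sum_{x\in I,y\notin I}J(x-y)X_xX_y$. With $f=X-m\varepsilon$ we have $X_xX_y-m^2\varepsilon_x\varepsilon_y=f(x)X_y+m\varepsilon_xf(y)$, and Lemma 3.2 gives (3.2).

For the second claim we estimate $\sum_{x\in I,y\notin I}J(x-y)\varepsilon_y$. For $N$ large, the two arcs of length $r/4$ adjacent to $I$ lie within distance $r/2$ of the interface. By reflection their contributions cancel, except for the at most $a\rho$ sites between $I$ and the interface, which give $O(\rho^\alpha)$. The remaining sites give at most $C|I|r^{\alpha-1}\le C\rho^\alpha$. ∎

The following operation will be called *balancing at $b$*. Suppose that $X-m\varepsilon$ is flat, that $b$ is a clean interface, and that $S_\Lambda(X)-M=O(\sqrt{\rho r})$. Starting from $b$, flip $X$ and $\varepsilon$ site by site, on the side where $\varepsilon$ has the sign of $S_\Lambda(X)-M$. Each flip changes $S_\Lambda(X)$ by $\pm2$, and the first $t$ spins sum to $\pm mt+O(\sqrt{\rho t})$. We therefore reach $\Sigma$ after $O(\sqrt{\rho r})$ flips, and we stop there. Throughout, $X-m\varepsilon$ stays flat, and by Lemma 3.3 the energy stays within $O(\rho^\alpha)$ of its initial value.

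**Paths.** Let $\Sigma^*=\{X:|S_\Lambda(X)-M|\le8\}$. A *path* $\pi$ is a finite sequence in $\Sigma^*$ whose first and last elements $\pi_-,\pi_+$ belong to $\Sigma$. Consecutive elements must either differ at no more than two sites, or belong to $\Sigma$ and differ by a unit rotation. If paths carry masses $q(\pi)\ge0$, the *load* at $X$ is the total mass of the paths that visit $X$.

**Lemma 3.4.** *If the load at every $X$ is at most $L^Qw(X)$, then for every $A\subset\Sigma$*
$$
\sum_\pi q(\pi)\,|1_A(\pi_-)-1_A(\pi_+)|\le L^Q\partial(A).
$$

**Proof.** Removing one spin and reinserting it elsewhere shifts an arc by one unit. As in [4], this changes $H$ by at most $C+C\sum_n n\,(J(n)-J(n+1))=O(1)$. Such a reinsertion is a sequence of neighbour exchanges whose intermediate states are themselves reinsertions. A unit rotation is one reinsertion, and a transposition is two.

For $X\in\Sigma^*$ define $\bar X\in\Sigma$ by flipping the first few spins, at most four, of the sign in excess. If $X,X'$ are consecutive on a path, then $\bar X$ and $\bar X'$ are related by a unit rotation or by at most five transpositions. They are thus joined by exchanges in $\Sigma$ through states of weight at least $cw(X)$. Each exchange is used by at most $L^C$ pairs $(X,X')$. Therefore
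$$
\sum_{(X,X')}w(X)\,|1_A(\bar X)-1_A(\bar X')|\le L^C\partial(A),
$$
and the lemma follows from the triangle inequality along each path. ∎

To respect the conservation law we use a discrete form of the mountain climbing theorem [32].

**Lemma 3.5.** *Let $F$ be a function on a rectangle of $\mathbb Z^2$ that changes by at most $4$ along each edge. Suppose that $F$ vanishes at two boundary points, is nonnegative on one of the boundary arcs between them, and is nonpositive on the other. Then the two points are joined by a lattice path on which $|F|\le8$.*

**Proof.** Otherwise, by planar duality, the two boundary arcs are joined inside $\{|F|>8\}$ by a path that may use diagonal steps. Along it $F$ changes by at most $8$ per step, so it keeps its sign. This contradicts the boundary conditions. ∎

Given $V\subset\Lambda$, a *fibre* is a maximal set of configurations of $\Sigma$ that agree outside $V$.

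**Lemma 3.6.** *Suppose that $\sum_{x\in V\cap I,\,y\in V\setminus I}J(x-y)\le Q\log L$ for every arc $I$. If $w(D\cap\Phi)\le\gamma w(\Phi)$ for every fibre $\Phi$, then $D$ is $2\gamma$-unstable.*

**Proof.** Let $\sigma\ne\sigma'$ belong to $\Phi$. The function $s(k)=S_{[0,k)}(\sigma'-\sigma)$ is well defined on the ring. Let it be minimal at $k_0$ and maximal at $k_0+\ell$, where $0<\ell<L$.

For $0\le i\le L-\ell$ and $0\le j\le\ell$, let $X$ agree with $\sigma'$ on $I=[k_0-i,k_0+j)$ and with $\sigma$ elsewhere. Then $S_\Lambda(X)-M=s(k_0+j)-s(k_0-i)$. This is nonnegative if $i=0$ or $j=\ell$, and nonpositive if $j=0$ or $i=L-\ell$. Lemma 3.5 gives a path from $\sigma$ to $\sigma'$ made of such configurations. Give it mass $w(\sigma)w(\sigma')/w(\Phi)$.

We bound the load by the encoding method of [20]. Let $Y$ agree with $\sigma$ on $I$ and with $\sigma'$ elsewhere. The triple $(X,Y,I)$ determines $(\sigma,\sigma')$, and
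$$
H(X)+H(Y)-H(\sigma)-H(\sigma')=\sum_{x\in I,\,y\notin I}J(x-y)(\sigma-\sigma')_x(\sigma-\sigma')_y. \tag{3.3}
$$
Hence $w(\sigma)w(\sigma')\le L^Qw(X)w(Y)$. Flipping at most four spins of $V$ brings $Y$ into $\Phi$, so $\sum_Yw(Y)\le L^Cw(\Phi)$. Lemma 3.4 now gives
$$
\sum_\Phi \frac{w(\Phi\cap A)\,w(\Phi\setminus A)}{w(\Phi)}\le L^Q\partial(A).
$$
The fibres with $w(\Phi\cap A)\le w(\Phi)/2$ thus contribute at most $2L^Q\partial(A)$ to $w(A\cap D)$. On every other fibre, $w(D\cap\Phi)\le2\gamma w(A\cap\Phi)$. ∎

The last lemma uses an interface as a reservoir of magnetization.

**Lemma 3.7.** *Let $X_0,\dots,X_n$ be spin configurations such that $X_0,X_n\in\Sigma$ and consecutive ones differ at no more than one site. Suppose that $|S_\Lambda(X_j)-M|\le a\sqrt{\rho r}$ and that $X_j-m\varepsilon_j$ is $a$-flat, where all the $\varepsilon_j$ have a clean interface at the same point $b$, with the same orientation. Then there is a path from $X_0$ to $X_n$ whose elements have the form $X_j^I$, with $I$ an arc and $H(X_j^I)=H(X_j)+O(\rho^\alpha)$.*

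**Proof.** Say that $\varepsilon_j=+1$ to the right of $b$. For $X\in\{X_0,X_n\}$, let $\tau_+(X)$ minimize $S_{[b,b+k)}(X)$ and let $\tau_-(X)$ maximize $S_{[b-k,b)}(X)$, over $0\le k\le r/2$. Flatness gives $\tau_\pm\le a^2\rho/m^2$.

Take a list of triples $(j,\tau_+,\tau_-)$ going monotonically from $(0,\tau_\pm(X_0))$ to $(n,\tau_\pm(X_n))$, in which one entry changes by one unit at a time. Choose an integer $T\le C\sqrt{\rho r}$ with $mT-a\sqrt{\rho T}\ge a\sqrt{\rho r}$. To a triple and an integer $t\in[-T,T]$ associate the configuration $X_j^I$, where
$$
I=[b+\tau_+,\,b+\tau_++t)\ \text{ if }t\ge0,\qquad I=[b-\tau_-+t,\,b-\tau_-)\ \text{ if }t\le0 .
$$
Let $F=S_\Lambda(X_j^I)-M$. By the choice of $T$, we have $F\le0$ for $t=T$ and $F\ge0$ for $t=-T$. At both ends of the list, the choice of $\tau_\pm$ gives $F\le0$ for $t\ge0$ and $F\ge0$ for $t\le0$. Lemma 3.5 provides the path, and Lemma 3.3 the energy bound. ∎

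## 4 Proof of the Proposition 2.4

We first study one window with arbitrary boundary condition and field. Let $W=[-n,n]\cap\mathbb Z$, $\tau\in[-1,1]^{\mathbb Z\setminus W}$ and $h\in\mathbb R$. Let $P^{\tau,h}$ be the probability on $\{-1,1\}^W$ proportional to
$$
\exp\Big(\beta\sum_{\{x,y\}\subset W}J(x-y)\sigma_x\sigma_y+\beta\sum_{x\in W,\,y\notin W}J(x-y)\sigma_x\tau_y+hS_W(\sigma)\Big).
$$
The boundary term is $O(n^\alpha)$. By the DLR equations, for every event $E$ depending on the spins in $W$,
$$
e^{-Cn^\alpha}\mu^\pm(E)\le P^{\tau,0}(E)\le e^{Cn^\alpha}\mu^\pm(E). \tag{4.1}
$$

**Lemma 4.1.** *There are $\lambda_0<\infty$ and $\eta\in(0,1/8)$, depending only on $\alpha,\beta,\delta$, such that the following hold uniformly in $\tau$ and $h$.*

*(a) If $|h|\ge\lambda_0n^{\alpha-1}$, then $P^{\tau,h}\big(|S_W(\sigma)|\le(m-\delta/2)|W|\big)\le e^{-n^\alpha}$.*

*(b) For every $\kappa>0$ there is $c_\kappa>0$ such that, if $n$ is large and $|h|\le\lambda_0n^{\alpha-1}$, then with $P^{\tau,h}$-probability at least $1-e^{-c_\kappa n^\alpha}$ there is a monotone $\varepsilon_W:W\to\{-1,1\}$ with*
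$$
|S_I(\sigma-m\varepsilon_W)|\le\kappa n\qquad\text{for all intervals }I\subset[-\eta n,\eta n]. \tag{4.2}
$$

**Proof.** (a) Let $h>0$; the other case is symmetric. By (4.1) and Jensen's inequality, $P^{\tau,0}(e^{hS_W})\ge e^{hm|W|-Cn^\alpha}$. The probability in question is therefore at most $e^{Cn^\alpha-h\delta|W|/2}$, and it suffices to take $\lambda_0$ large.

(b) Write $u_n(x)=\sigma_{\lfloor nx\rfloor}$ for $x\in\Omega=(-1,1)$, and extend $J(x)=|x|^{\alpha-2}$ to real $x$. The unit ball of $L^\infty(\Omega)$ is compact for the weak-$*$ topology, which is induced there by the distance $\sup_I|\int_I(u-v)|$, the supremum being over intervals.

Suppose that the claim fails for some $\kappa$. Then along a sequence $P_n=P^{\tau_n,h_n}$ the exceptional event has probability $e^{-o(n^\alpha)}$. Passing to a subsequence, we may assume that $h_nn^{1-\alpha}\to\lambda$ and that the rescaled $\tau_n$ converge weakly to some $\tau$. By compactness there is a profile $u$, which on $(-\eta,\eta)$ is not a monotone function with values $\pm m$, such that
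$$
\limsup_n\, n^{-\alpha}\log P_n(u_n\in\mathcal N)=0\qquad\text{for every neighbourhood }\mathcal N\text{ of }u. \tag{4.3}
$$
We shall reach a contradiction if $\eta$ is small. Note that $P_n\le e^{Cn^\alpha}\mu^\pm$, by (4.1) and the bound on $h_n$.

*Step 1: $|u|\le m$.* By the GHS inequality [18], the variance of $S_I$ does not increase when a positive field is applied on $I$. With Lemma 3.1(a) this gives $\log\mu^+(e^{tS_I(\sigma-m)})\le \chi t^2|I|/2$ for $t\ge0$. An excess of order $n$ above the mean therefore has probability exponentially small in $n$, and (4.3) forces $u\le m$. Using $\mu^-$ we get $u\ge-m$.

*Step 2: $|u|=m$, and $u$ has bounded energy.* Fix $\theta>0$. Let $T=\sum J(x-y)(m^2-\sigma_x\sigma_y)$, the sum being over the pairs in $W$ at distance at least $\theta n$. Let $\mu'$ be the plus state in which the couplings of these pairs are halved. Then $\mu^+$ is proportional to $e^{-\beta T/2}\mu'$.

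The function $\sigma_y+\sigma_z-\sigma_y\sigma_z$ is increasing. By the FKG inequality [14], the covariance of $\sigma_x$ with $\sigma_y\sigma_z$ is thus at most its covariance with $\sigma_y+\sigma_z$. Interpolating between the two sets of couplings and using Lemma 3.1(a), we obtain $\mu'(\sigma_x)\ge m-C(\theta n)^{\alpha-1}$.

By FKG again, $\mu'(T)\le o(n^\alpha)$. Jensen's inequality gives $\mu'(e^{-\beta T/2})\ge e^{-o(n^\alpha)}$, and hence
$$
\mu^+(T\ge tn^\alpha)\le\exp\big(-\beta tn^\alpha/2+o(n^\alpha)\big).
$$
Up to a vanishing error, $n^{-\alpha}T$ is a weakly continuous function of $u_n$. Using (4.3), and then letting $\theta\downarrow0$, we get
$$
\iint_{\Omega^2}J(x-y)\big(m^2-u(x)u(y)\big)\,dx\,dy\le C. \tag{4.4}
$$
The bracket is at least $m(m-|u(x)|)\ge0$, and $J$ is not integrable at the origin. Therefore $|u|=m$ almost everywhere.

*Step 3: $u$ is a minimizer.* For $v:\Omega\to\{-m,m\}$ let
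$$
\mathcal E(v)=\frac\beta4\iint_{\Omega^2}J(x-y)(v(x)-v(y))^2-\int_\Omega\psi v,\qquad \psi(x)=\lambda+\beta\int_{|y|>1}J(x-y)\tau(y)\,dy .
$$
Let $F\subset\Omega$ be a finite union of intervals. Flipping the spins in $nF$ is a bijection, and $J(x-y)$ is integrable on $F\times(\mathbb R\setminus F)$. Hence, for $u_n\in\mathcal N$, the flip multiplies the weight by $\exp\big(-n^\alpha[\mathcal E(u^F)-\mathcal E(u)+o(1)]\big)$, where the error vanishes as $n\to\infty$ and $\mathcal N$ shrinks. Since probabilities are at most one, (4.3) gives $\mathcal E(u^F)\ge\mathcal E(u)$.

We extend this inequality to every measurable $F\subset[-1/2,1/2]$ for which ${\rm Per}(F)=\int_F\int_{\mathbb R\setminus F}J$ is finite. Mollifying $1_F$ does not increase the seminorm $\iint J(x-y)|f(x)-f(y)|$. By the coarea formula and Fatou's lemma, the mollified functions have regular superlevel sets $F_k$ with $1_{F_k}\to1_F$ a.e. and ${\rm Per}(F_k)\to{\rm Per}(F)$. These are finite unions of intervals. Scheffé's lemma gives ${\rm Per}(F_k\triangle F)\to0$, so that $\mathcal E(u^{F_k})\to\mathcal E(u^F)$.

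Thus $\mathcal E(v)\ge\mathcal E(u)$ whenever $v=u$ outside $[-1/2,1/2]$.

*Step 4: $u$ is monotone near the origin.* We use the comparison with translates of Savin & Valdinoci [31] and Cinti, Serra & Valdinoci [9]. Fix a smooth $\varphi$ supported in $(-1/2,1/2)$ and equal to $1$ on $[-1/4,1/4]$. For small $t$ let $v_t=u\circ({\rm id}+t\varphi)^{-1}$.

After a change of variables, the kernel in $\mathcal E(v_t)$ is multiplied by
$$
\Big(1+t\,\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^{\alpha-2}\big(1+t\varphi'(x)\big)\big(1+t\varphi'(y)\big).
$$
Moreover $\psi,\psi',\psi''$ are bounded by $C$ on $[-1/2,1/2]$. By (4.4), the function $t\mapsto\mathcal E(v_t)$ has second derivative at most $C$. It is minimal at $0$, so $\mathcal E(v_t)\le\mathcal E(u)+Ct^2$.

With $d=v_t-u$ we have the identity
$$
\mathcal E(u\vee v_t)+\mathcal E(u\wedge v_t)=\mathcal E(u)+\mathcal E(v_t)-\beta\iint J(x-y)\,d_+(x)\,d_-(y).
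$$
By Step 3, the double integral is at most $Ct^2$.

Since $u$ is not monotone on $(-\eta,\eta)$, it has Lebesgue points $x_1<x_2<x_3$ there with alternating values. On that interval $d(x)=u(x-t)-u(x)$. The integrals of $d$ over $[x_1,x_2]$ and $[x_2,x_3]$ are therefore $\pm2mt+o(t)$, with opposite signs. The double integral is then at least $(2\eta)^{\alpha-2}(4m^2-o(1))t^2$. As $C$ depends on neither $\eta$ nor $\kappa$, this is a contradiction for $\eta$ small. ∎

We return to the ring. Take $n=\lceil4r_0/\eta\rceil$, and fix $\kappa=\kappa(N)>0$ such that $\kappa n\le\rho/50$. A *window* is an arc of $2n+1$ sites. It is *good* if (4.2) holds for some monotone $\varepsilon_W$, and *mixed* if $|S_W(\sigma)|\le(m-\delta/2)|W|$.

*If all windows are good, then $\sigma\in\mathcal G_{r_0}$.* Cut $\Lambda$ into blocks with lengths between $\rho/20$ and $\rho/10$. On each block let $\varepsilon$ be the sign of the sum of the spins, with ties broken arbitrarily. Since $\rho/50<m\rho/20$, on the central $4r_0$ sites of any window $\varepsilon$ can differ from $\varepsilon_W$ only on the block where $\varepsilon_W$ jumps. In particular $\varepsilon$ is monotone there, so its segments have length at least $r_0$. For $|I|\le r_0$ we get
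$$
|S_I(\sigma-m\varepsilon)|\le\min\{2|I|,\ \rho/50+\rho/5\}\le\sqrt{\rho|I|}.
$$

Every $\sigma\in\Sigma\setminus\mathcal G_{r_0}$ thus has a window $W$ that is not good. It also has a mixed window $U$. Indeed, the mean of $S_U(\sigma)/|U|$ over all positions of $U$ is $M/L$, and $S_U(\sigma)$ changes by at most $2$ when $U$ is shifted.

Next we construct a reservoir. Each sign occurs at least $\delta L/2$ times in $\sigma$. Walk around the ring from $0$ until one sign has occurred $\lceil\delta L/4\rceil$ times. The other sign then occurs at least $\delta L/4$ times in the remaining arc. In each of the two arcs, keep the residue class modulo $\lceil\sqrt L\rceil$ that is richest in the corresponding sign, and discard the boundedly many sites that lie in $W\cup U$. The resulting set $R$ has at most $3\sqrt L$ sites, and
$$
R\text{ contains at least }\delta\sqrt L/5\text{ spins of each sign.} \tag{4.5}
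$$

There are at most $L^5$ triples $(W,U,R)$ of this form. Fix one. Let $D$ be the set of $\sigma\in\Sigma$ for which $W$ is not good, $U$ is mixed and (4.5) holds. Put $V=W\cup U\cup R$. Since $R$ is sparse, $\sum_{x\in R}\sum_{y\in V\setminus\{x\}}J(x-y)\le C$. The interaction inside $V$ across any arc is then at most $Cn^\alpha\le Q\log L$, as Lemma 3.6 requires.

Let $\Phi$ be a fibre containing some $\sigma^0\in D$. Up to a factor $e^{O(1)}$, the weight on $\Phi$ is proportional to
$$
w_1(\sigma_{W\cup U})\prod_{x\in R}e^{a_x\sigma_x}.
$$
Here $|a_x|\le C$, and $w_1$ is the Gibbs weight on $W\cup U$ with boundary condition $\sigma^0$ outside $V$ and $0$ on $R$.

Choose $h$ so that independent spins on $R$ with weights $e^{(a_x+h)\sigma_x}$ have expected sum $S_R(\sigma^0)$. The odds of these spins are comparable to one another, so by (4.5) each of them takes each value with probability at least $c$. Their sum has standard deviation of order $L^{1/4}$, whereas $S_R$ varies by only $O(n)$ on $\Phi$. By the local limit theorem for independent Bernoulli variables [30], the values that $S_R$ takes on $\Phi$ all have the same probability up to a factor $2$.

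Since $S_R+S_{W\cup U}$ is constant on $\Phi$, the law of $\sigma_{W\cup U}$ under $\nu(\cdot\,|\,\Phi)$ is at most $C$ times the probability proportional to $w_1e^{hS_{W\cup U}}$. The conditional laws of the latter on $U$ and on $W$ have the form $P^{\tau,h}$, up to a factor $1+o(1)$ caused by the sites near the antipode.

If $|h|\ge\lambda_0n^{\alpha-1}$, we apply Lemma 4.1(a) to $U$. Otherwise we apply Lemma 4.1(b) to $W$. As $n^\alpha\ge K\log L$, in both cases
$$
w(D\cap\Phi)\le C\,L^{-K\min\{1,c_\kappa\}}\,w(\Phi)\le L^{-8}w(\Phi)
$$
for $K$ large. Lemma 3.6 and a union over the triples complete the proof. ∎

## 5 Proof of the Proposition 2.5

For each scale $r$ and each $\sigma\in\mathcal G_r$ we fix one skeleton $\varepsilon$.

**Lemma 5.1.** *Let $r<r_*$. Let $D_r$ be the set of $\sigma\in\mathcal G_r$ for which some arc $I$ contained in one segment satisfies $|I|\le2r$ and $|S_I(\sigma-m\varepsilon)|>\sqrt{\rho r}/3$. Then $D_r$ is $L^{-3}$-unstable.*

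**Proof.** Choose such an arc $I$ for each $\sigma\in D_r$, and let $s$ be the value of $\varepsilon$ on $I$. Since $|I|\le L/4$, we may also regard $I$ as an interval of $\mathbb Z$. Let $p$ be the law of the spins in $I$ under $\mu^+$. For a word $\zeta\in\{-1,1\}^I$, let $\sigma[\zeta]$ equal $s\zeta$ on $I$ and $\sigma$ elsewhere. Define $\xi$ by $\sigma=\sigma[\xi]$.

Call $\zeta$ *admissible* if $\zeta-m$ is $2$-flat, and *deviant* if $|S_I(\zeta-m)|>\sqrt{\rho r}/3$. The word $\xi$ is both. Admissibility can fail only on intervals longer than $\rho$. For $L$ large, Lemma 3.1(b) therefore gives
$$
p(\text{not admissible})\le CL^3e^{-c\rho^\alpha}\le\tfrac12,\qquad p(\text{deviant})\le CL\exp(-cN^{\alpha/2}\rho^\alpha). \tag{5.1}
$$

Let $\zeta$ be admissible. Let $\zeta_j$ consist of the first $j$ letters of $\zeta$ followed by the remaining letters of $\xi$. Let $\zeta_j'$ be the complementary word, and put $X_j=\sigma[\zeta_j]$.

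By (3.1), two words whose difference is flat have the same interaction with any exterior configuration, up to $O(\rho^\alpha)$. Both the ratio of their weights $w(\sigma[\cdot])$ and, by the DLR equations, the ratio of their probabilities $p$ are thus given by their internal energies, up to a factor $e^{O(\rho^\alpha)}$. By (3.3) and (3.1), the internal energies of $\zeta_j$ and $\zeta'_j$ add up to those of $\xi$ and $\zeta$, with an error $O(\rho^\alpha)$. Consequently
$$
w(\sigma)\,p(\zeta)\le e^{C\rho^\alpha}\,w(X_j)\,p(\zeta_j'). \tag{5.2}
$$

All the $X_j-m\varepsilon$ are flat, and $S_\Lambda(X_j)-M=O(\sqrt{\rho r})$. Continue the sequence $X_0,\dots,X_{|I|}$ by balancing at one interface of $\varepsilon$, and apply Lemma 3.7 at another interface. This gives a path starting at $\sigma$. Give it mass $w(\sigma)p(\zeta)$.

Each element $X$ of this path is obtained from some $X_j$ by flipping two arcs, and $w(X_j)\le e^{C\rho^\alpha}w(X)$. There are at most $L^C$ choices for $I$, $s$, $j$ and the two arcs. Together with $X$ and $\zeta_j'$, they determine $(\sigma,\zeta)$. Summing (5.2) over $\zeta_j'$ shows that the load is at most $L^Qw(X)$.

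At the end of the path the complementary word is $\xi$, which is deviant. By (5.1) and (5.2), the total mass of the paths that end at $X$ is at most
$$
L^C\exp\big((C-cN^{\alpha/2})\rho^\alpha\big)\,w(X)\le L^{C-K}w(X)
$$
for $N$ large. This is where we need the constants to be independent of $N$. The mass leaving each $\sigma\in D_r$ is at least $w(\sigma)/2$. By Lemma 3.4,
$$
\tfrac12w(A\cap D_r)\le\sum_\pi q(\pi)1_A(\pi_+)+L^Q\partial(A)\le L^{C-K}w(A)+L^Q\partial(A),
$$
and we take $K$ large. ∎

The static result of [8] uses the fact that bringing droplets together lowers the energy. The next lemma needs a version of this on the ring, along a path which meets no barrier.

**Lemma 5.2.** *Let $r\le r_*$. Let $D_r'$ be the set of $\sigma\in\mathcal G_r$ whose skeleton has at least four segments, one of them of length at most $8r/\delta$. Then $D'_r$ is $L^{-3}$-unstable.*

**Proof.** Let $I_0,I_1,I_2,I_3$ be consecutive segments with $|I_1|\le8r/\delta$. Let $P$ be the union of all segments other than $I_2$ that have the sign of $I_2$. Then $P\supset I_0$. For $|t|\le r/4$, let $\varepsilon_t$ be obtained from $\varepsilon$ by translating $I_2$ by $t$. We have
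$$
g(t):=H(\varepsilon_t)={\rm const}-4\sum_{x\in I_2,\,y\in P}J(x+t-y).
$$
As a function of $k\in\{1,\dots,L-1\}$, the coupling on the ring is $\max\{k^{\alpha-2},(L-k)^{\alpha-2}\}$. Its second difference is at least $ck^{\alpha-4}$. Keeping only the first $r$ sites of $I_2$ and the last $r$ sites of $I_0$, we find
$$
g(t+1)-2g(t)+g(t-1)\le-cr^{\alpha-2}.
$$
Hence, in one of the two directions, $g(t)\le g(0)-ct^2r^{\alpha-2}$ for all $|t|\le r/4$.

Move $I_2$ by $r/4$ in that direction, by flipping sites of $\varepsilon$ alternately at its two ends. Flip the same sites of $\sigma$. Along this sequence the difference between the configuration and $m$ times the modified $\varepsilon$ stays flat, and the magnetization is $M+O(\sqrt{\rho r})$. By (3.2), used twice, the energy never exceeds $H(\sigma)+C\rho^\alpha$, and at the end it is at most $H(\sigma)-cr^\alpha+C\rho^\alpha$.

Now balance at the interface between the translated $I_2$ and $I_3$. Then apply Lemma 3.7 at the interface between $I_0$ and $I_1$, which has remained clean. Give the resulting path the mass $w(\sigma)$.

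Its elements are obtained from $\sigma$ by flipping at most four arcs, and have weight at least $e^{-C\rho^\alpha}w(\sigma)$. So the load is at most $L^Qw(X)$. Since $r\ge N\rho$, for $N$ large the endpoint has weight at least $e^{\rho^\alpha}w(\sigma)=L^Kw(\sigma)$. Lemma 3.4 gives $w(A\cap D_r')\le L^{C-K}w(A)+L^Q\partial(A)$, and we take $K$ large. ∎

**Proof of (i).** Let $r<r_*$ and $\sigma\in\mathcal G_r\setminus(D_r\cup D_r')$. All its segments have length at least $2r$. If there are four or more, this holds because $\sigma\notin D_r'$. If there are two, it holds because each has length at least $\delta L/4$.

An arc with $r<|I|\le2r$ splits into at most three pieces, each inside one segment. Since $\sigma\notin D_r$, we get $|S_I(\sigma-m\varepsilon)|\le\sqrt{\rho r}\le\sqrt{\rho|I|}$. Therefore $\sigma\in\mathcal G_{2r}$.

Moreover $\mathcal G_{r_*}\setminus\mathcal G\subset D'_{r_*}$, because $L\le8r_*/\delta$. Thus $\mathcal G_{r_0}\setminus\mathcal G$ is covered by $O(\log L)$ sets, each of which is $L^{-3}$-unstable. ∎

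**Proof of (ii).** Take $r=r_*$, so that Lemma 3.2 applies to arcs of any length. Let $\sigma,\sigma'\in\mathcal G$, with skeletons $\varepsilon,\varepsilon'$ having two segments each.

First rotate $\sigma$, one unit at a time, until the two plus segments start at the same point $b$. This does not change the weight. By (2.3), the lengths of these segments differ by $O(\sqrt{\rho r})$. Next flip, one by one, the sites between their right ends, starting from the interface of $\sigma$, and call the result $\sigma''$. By Lemma 3.3 the energy stays within $O(\rho^\alpha)$ of $H(\sigma)$, and $\sigma''-m\varepsilon'$ is flat.

Finally, for $0\le j\le L$, let $X_j$ agree with $\sigma'$ on $[b,b+j)$ and with $\sigma''$ elsewhere, and let $Y_j$ be the complementary configuration. Since $\sigma''-\sigma'$ is flat, (3.3) and (3.1) give
$$
w(\sigma)w(\sigma')\le e^{C\rho^\alpha}w(X_j)w(Y_j). \tag{5.3}
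$$
Apply Lemma 3.7 at $b$ to the part of the sequence that follows the rotations. We obtain a path from $\sigma$ to $\sigma'$. Give it mass $w(\sigma)w(\sigma')/w(\Sigma)$.

An element $X$ that comes from the first two stages determines $\sigma$ up to $L^C$ choices, and $w(\sigma)\le L^Qw(X)$. Summing over $\sigma'$ bounds this part of the load by $L^Qw(X)$.

In the last stage, $Y_j-m\varepsilon'$ is flat and $S_\Lambda(Y_j)-M=O(\sqrt{\rho r})$. Balancing $Y_j$ at $b$ gives some $\hat Y\in\Sigma$ with $w(Y_j)\le L^Qw(\hat Y)$. The pair $(X,\hat Y)$ determines $(\sigma,\sigma')$ up to $L^C$ choices. Summing (5.3) over $\hat Y$ bounds this part of the load by $L^Qw(X)$ as well. Lemma 3.4 now gives (ii). ∎

## 6 Appendix: Blocks, islands and the plus phase

We prove Lemma 3.1. Let $J/2\le\tilde J\le J$. We work in a finite interval with plus boundary conditions. All the bounds are uniform in the interval and pass to the limit.

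We use two standard facts, see [1], [19]. First, in the Edwards–Sokal coupling the sites connected to the boundary have spin $+1$, and the other clusters receive independent uniform signs. Second, the wired random cluster measure dominates independent percolation with edge probabilities $\tanh(\beta\tilde J_{xy})\ge1-e^{-\beta J(x-y)/2}$. Hence $\sigma$ can be coupled with independent percolation on $\mathbb Z$, with the latter probabilities, so that $\sigma=+1$ on the infinite clusters.

**6.1 Bad blocks.** The construction is a variant of the renormalization schemes of [29], [11]. A *block* is a dyadic interval $[k2^j,(k+1)2^j)$. The *core* of a singleton is itself. A larger block $B$ is *bad* in either of two cases:

- the cores of its two halves have fewer than $|B|/20$ sites in total;
- both of these cores are nonempty, and no open edge joins them.

The core of $B$ is empty if $B$ is bad, and is the union of the cores of its halves otherwise. Cores are connected, so a site that lies in no bad block belongs to an infinite cluster. Disjoint blocks are bad independently.

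We claim that, for $\beta$ large and $b=\beta/6400$,
$$
\mathbb P(B\text{ is bad})\le e^{-b|B|^\alpha}. \tag{6.1}
$$
We argue by induction on $|B|$. Nonempty cores of the halves have at least $|B|/40$ sites, so the second case has probability at most $e^{-2b|B|^\alpha}$.

In the first case, the number $Y$ of sites covered by bad proper subblocks exceeds $0.95|B|$. Let $\theta=0.95\,b\,(|B|/2)^{\alpha-1}$, so that $\theta|B'|\le0.95\,b|B'|^\alpha$ for every proper subblock $B'$. Write $e^{\theta Y}$ as the product of $1+(e^{\theta|B'|}-1)$ over the maximal bad proper subblocks, expand, and use independence. For $b$ large this gives
$$
\log\mathbb E\,e^{\theta Y}\le\sum_{B'\subsetneq B}e^{-b|B'|^\alpha}\big(e^{\theta|B'|}-1\big)\le\theta|B|\sum_{j\ge0}e^{-0.05\,b\,2^{j\alpha}}\le0.05\,\theta|B| .
$$
Since $2^{1-\alpha}>\sqrt2$, the first case has probability at most $e^{-0.9\theta|B|}\le e^{-1.2b|B|^\alpha}$. This proves (6.1). A union bound over the blocks containing $0$ gives $m\ge1/2$.

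**6.2 Islands.** We use duplicated variables as in [23]. Let $\sigma,\sigma'$ be independent samples, and put $t=(\sigma-\sigma')/2$. Given $\sigma+\sigma'$, the field $t$ is an Ising model on $\{\sigma\ne\sigma'\}$ with couplings $2\tilde J$, zero field and free boundary conditions. Its Edwards–Sokal bonds can be realized as a subset of a family of *links*. The links are present independently of each other and of the two samples, with probabilities $1-e^{-4\beta J(x-y)}$.

Call a block *marked* if it is bad for one of the two samples. Join two maximal marked blocks when there is a link between them, and call the resulting components *islands*. Every cluster of $t$ lies in an island.

Let $\mathcal T$ be a finite family of disjoint blocks, of total length $|\mathcal T|$. Let $E_{\mathcal T}$ be the event that these blocks are marked and are connected by the links between them. Such events are independent for families with disjoint supports. We claim that, for $\beta$ large and every $x$,
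$$
\sum_{\mathcal T\text{ covering }x}\mathbb P(E_{\mathcal T})\,e^{2|\mathcal T|^\alpha}\le1. \tag{6.2}
$$

Write $J(B,B')=\sum_{x\in B,y\in B'}J(x-y)$. By (6.1) and the subadditivity of $v\mapsto v^\alpha$, the left side is bounded by a sum over trees of blocks, rooted at the block containing $x$. Vertices have weight $z(B)=2e^{-(b-2)|B|^\alpha}$, and edges have weight $4\beta J(B,B')$.

Let $Z_k(B)$ be the sum over the trees of depth at most $k$ rooted at $B$, without the weight of the root. Then $Z_0=1$. If $Z_k(B')\le e^{|B'|^\alpha}$ for all $B'$, then
$$
\log Z_{k+1}(B)\le\sum_{B'\cap B=\emptyset}4\beta J(B,B')\,z(B')\,e^{|B'|^\alpha}\le8\beta\,J(B,\mathbb Z\setminus B)\sum_{j\ge0}e^{-(b-3)2^{j\alpha}} .
$$
Since $J(B,\mathbb Z\setminus B)\le C(\alpha)|B|^\alpha$, this is at most $|B|^\alpha$ for $\beta$ large. Finally $\sum_{B\ni x}z(B)e^{|B|^\alpha}\le1$, which proves (6.2).

In particular, the island of $x$ has at least $\lambda$ sites with probability at most $e^{-2\lambda^\alpha}$. The covariance of $\sigma_x$ and $\sigma_y$ equals $2\,\mathbb E(t_xt_y)$, which is twice the probability that $x$ and $y$ lie in the same cluster of $t$. This proves Lemma 3.1(a).

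**6.3 Concentration.** Let $\lambda\ge1$ and $0<\theta\le\lambda^{\alpha-1}$. Let $\Pi$ be the product of $\cosh(\theta|\mathcal C\cap I|)$ over the clusters $\mathcal C$ of $t$. The clusters have independent uniform signs, so
$$
\mathbb P(|S_I(t)|\ge\lambda)\le2e^{-\theta\lambda/2}+\mathbb P(\Pi>e^{\theta\lambda/2}).
$$
Since $\cosh u\cosh v\le\cosh(u+v)$ for $u,v\ge0$, the variable $\Pi$ is at most the product of $\cosh(\theta|\mathcal T|)$ over the islands $\mathcal T$ that meet $I$.

Let $E$ be the event that all these islands have at most $\lambda$ sites. Its complement has probability at most $|I|e^{-2\lambda^\alpha}$. For $v\le\lambda$ we have $\cosh(\theta v)-1\le\theta^2v^2e^{v^\alpha}$. Expanding the product, and using independence and (6.2), we get
$$
\log\mathbb E(\Pi\,1_E)\le\sum_{\mathcal T\text{ meeting }I}\mathbb P(E_{\mathcal T})\,\theta^2|\mathcal T|^2e^{|\mathcal T|^\alpha}\le C_1\theta^2|I| .
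$$
With $\theta=\min\{\lambda^{\alpha-1},\lambda/(4C_1|I|)\}$, it follows that
$$
\mathbb P\big(|S_I(\sigma)-S_I(\sigma')|\ge2\lambda\big)\le|I|e^{-2\lambda^\alpha}+3e^{-\theta\lambda/4}.
$$
Take $\tilde J=J$ and pass to the infinite volume limit. By part (a) and Chebyshev's inequality, $|S_I(\sigma'-m)|\le\sqrt{2\chi|I|}$ with probability at least $1/2$. Therefore
$$
\mu^+\big(|S_I(\sigma-m)|\ge2\lambda+\sqrt{2\chi|I|}\big)\le2|I|e^{-2\lambda^\alpha}+6e^{-\theta\lambda/4}.
$$
This gives Lemma 3.1(b) for deviations larger than $C\sqrt{|I|}$. For smaller deviations the bound is trivial. ∎
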